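\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\re}{\operatorname{Re}}

\title[A Short Proof of Exponential Mixing]{Expanding on Average Diffeomorphisms:\\ A Short Proof of Exponential Mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

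\begin{document}

\begin{abstract}
We give a short proof of the theorem of DeWitt and Dolgopyat on quenched exponential mixing for expanding on average, area preserving surface diffeomorphisms. The proof exhibits a negative Sobolev norm that contracts in mean square. It uses no stable manifolds, no pseudodifferential operators and no prior knowledge of ergodicity. It applies to $C^1$ maps and, if covectors expand on average, in every dimension.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{The main result}
This paper gives a short, self-contained proof that conservative random dynamics on a surface mixes exponentially fast if it expands on average. Let $M$ be a closed connected Riemannian manifold of dimension $d\ge2$, with a smooth volume $\vol$ of total mass one, and fix $f_1,\ldots,f_m\in\Diff^1_{\vol}(M)$. Let $\mu$ be the uniform Bernoulli measure on $\Sigma=\{1,\ldots,m\}^{\N}$ and let $\E$ denote expectation with respect to $\mu$. For $\omega\in\Sigma$ put $f^n_\omega=f_{\omega_n}\circ\cdots\circ f_{\omega_1}$. The tuple is called \emph{expanding on average} if, for some $n_0\in\N$ and $\lambda>0$,
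\begin{equation}\label{eq:exp}
\E\ln|Df^{n_0}_\omega v|\ge n_0\lambda\qquad\text{for every unit vector } v\in TM.
\end{equation}

For $C^2$ maps the following statement is the main theorem of DeWitt and Dolgopyat \cite[Thm.~1.1]{DD24}. (Connectedness of $M$ is implicit there, and is clearly necessary.)

\begin{thm}[Quenched Exponential Mixing]\label{thm:main}
Let $M$ be a surface, let $(f_1,\ldots,f_m)$ be an expanding on average tuple in $\Diff^1_{\vol}(M)$, and let $0<\beta<1$. Then there are $\eta,D_1>0$ and an almost surely finite random variable $C_\omega$ such that, for all $n\ge0$ and all $\phi,\psi\in C^\beta(M)$,
\begin{equation}\label{eq:mix}
\left|\int\phi\cdot(\psi\circ f^n_\omega)\,d\vol-\int\phi\,d\vol\int\psi\,d\vol\right|
\le C_\omega e^{-\eta n}\|\phi\|_{C^\beta}\|\psi\|_{C^\beta},
\end{equation}
and, for all $C>0$,
\begin{equation}\label{eq:tail}
\mu(\omega: C_\omega\ge C)\le D_1C^{-1}.
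\end{equation}
\end{thm}

The dimension enters our proof only in passing from vectors to covectors. A diffeomorphism $f$ sends $\xi\in T^*_xM$ to $f_*\xi=\xi\circ(D_xf)^{-1}$. Following \cite{DD25}, the tuple is called \emph{coexpanding on average} if, for some $n_0\in\N$ and $\lambda>0$,
\begin{equation}\label{eq:coexp}
\E\ln|(f^{n_0}_\omega)_*\xi|\ge n_0\lambda\qquad\text{for every unit covector }\xi\in T^*M.
\end{equation}
On a surface the two conditions are equivalent (see \S\ref{ss:covectors}), so Theorem \ref{thm:main} is a special case of the next result.

\begin{thm}\label{thm:general}
In any dimension, the conclusions of Theorem \ref{thm:main} hold for every coexpanding on average tuple in $\Diff^1_{\vol}(M)$. Moreover, one can take $\E\,C_\omega^2<\infty$.
\end{thm}

As in \cite{DD24}, mixing of the skew product follows. Let $\sigma$ be the shift on $\Sigma$, and put two words at distance $2^{-k}$ if they first differ in position $k$.

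\begin{cor}[Annealed Exponential Mixing]\label{cor:annealed}
In the setting of either theorem, let $F(\omega,x)=(\sigma\omega,f_{\omega_1}x)$ and $\nu=\mu\otimes\vol$. There are $\bar\eta,D>0$ such that, for all $n\ge0$ and $\Phi,\Psi\in C^\beta(\Sigma\times M)$,
\[
\left|\int\Phi\cdot(\Psi\circ F^n)\,d\nu-\int\Phi\,d\nu\int\Psi\,d\nu\right|
\le De^{-\bar\eta n}\|\Phi\|_{C^\beta}\|\Psi\|_{C^\beta}.
\]
In particular, every power of $F$ is ergodic.
\end{cor}

\subsection{Examples}
The linear case is a useful guide to the proof.

\begin{example}\label{ex:linear}
Let $A_1,\ldots,A_m\in\SL(d,\Z)$ generate a Zariski dense subgroup of $\SL(d,\R)$. Furstenberg's theory \cite[Ch.~III]{BL}, applied to the inverse transposes, shows that the action on $\mathbb{T}^d$ satisfies \eqref{eq:coexp}. This condition is $C^1$ open, so Theorem \ref{thm:general} covers all $C^1$ small conservative perturbations, including those whose derivative is merely continuous.
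\end{example}

Nonlinear examples on surfaces can be found in \cite{Chung, DK, Potrie}.

\subsection{Relationship with other works}
The proof in \cite{DD24} couples standard pairs by means of a finite time version of Pesin theory. It also shows that measures carried by curves equidistribute exponentially fast. We do not recover that additional result.

The work closest to ours is the spectral approach of DeWitt and Dolgopyat \cite{DD25}. For $C^\infty$ maps they use pseudodifferential calculus to deduce from \eqref{eq:coexp} an \emph{essential} spectral gap on Sobolev spaces of small index. A version for $C^{1+\alpha}$ maps is reported in \cite{DDZ}, and Ben Ovadia \cite{BO} proves quasi-compactness in that regularity for a class that includes dissipative systems. Bedrossian, Flynn and Punshon-Smith \cite{BFPS} had earlier used symbol calculus to obtain mean square decay of negative Sobolev norms, under further hypotheses that control the low frequencies. From \cite{BFPS, DD25} we take the idea that a negative moment bound for covectors should be read as an estimate in $H^{-s}$.

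An essential gap does not by itself give mixing. The shortest route to Theorem \ref{thm:main} that we know of in the literature therefore has two more stages. One first shows that all powers of the two point motion are ergodic. On surfaces this is done by a Hopf argument, which rests on Pesin theory and absolute continuity; see \cite{DK, Chung} and \cite[\S6]{DD24}. One then passes from annealed mixing of the two point motion to quenched mixing \cite{DKK, DD25b}. In higher dimension, DeWitt, Dolgopyat and Zhang \cite{DDZ} prove ergodicity for $C^3$ maps under a gap condition stronger than \eqref{eq:coexp}, using strong stable manifolds and a multilinear Kakeya estimate. In a related deterministic setting, Carrasco, Obata, Saghin and Yang \cite{COSY} obtain exponential mixing, up to a period, from strong positive recurrence.

Here a single inequality, Proposition \ref{prop:main}, replaces both the essential gap and the ergodicity argument. Exact decay laws or one step contraction for negative Sobolev norms were known in special models, such as the Kraichnan model \cite{CDG} and the Pierrehumbert model \cite{BC}. To our knowledge Theorem \ref{thm:general} is new, even as a statement about ergodicity, and so is the $C^1$ case of Theorem \ref{thm:main}. No result from the papers just discussed is used below.

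\section{Setting and basic definitions}

\subsection{Vectors and covectors}\label{ss:covectors}
By independence, if \eqref{eq:exp} or \eqref{eq:coexp} holds for $n_0$, then it holds for every multiple of $n_0$ with the same $\lambda$. A change of metric alters the left hand sides by an amount bounded independently of $n_0$. So neither condition depends on the metric, and the H\"older norms of two metrics are equivalent. After a conformal change we may assume that $\vol$ is the Riemannian volume.

Suppose $d=2$. In orthonormal bases $D_xf^n_\omega$ is a matrix $A$ of determinant $\pm1$. Hence $(A^T)^{-1}=\pm RAR^{-1}$, where $R$ is the rotation by $\pi/2$. This gives $|(f^n_\omega)_*\xi|=|D_xf^n_\omega(R^{-1}\xi)|$ for every $\omega$, so \eqref{eq:exp} and \eqref{eq:coexp} are equivalent. From now on $d$ is arbitrary and \eqref{eq:coexp} is assumed.

\subsection{Norms and quadratic forms}
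Functions are complex valued, $\|\cdot\|$ is the $L^2$ norm, and $L^2_0\subset L^2(M)$ is the subspace of functions of mean zero. Real quadratic forms are extended to complex covectors as Hermitian forms. For a nonnegative self-adjoint operator $A$ on a Hilbert space, we write
\[
A[\phi]=\|A^{1/2}\phi\|^2,
\]
with the value $+\infty$ outside the domain of $A^{1/2}$.

Let $\Delta\ge0$ be the Laplacian, so that $\Delta[\phi]=\int|\dd\phi|^2\,d\vol$ for $\phi\in H^1(M)$. Let $E_\Lambda\subset L^2_0$ be the span of the eigenfunctions with eigenvalue in $(0,\Lambda]$. On $L^2_0$, let $\Pi_\Lambda$ be the orthogonal projection onto $E_\Lambda$, and let $\Pi_\Lambda^\perp=1-\Pi_\Lambda$. We use two textbook facts \cite[Ch.~I]{Chavel}. First, $L^2_0$ has an orthonormal basis of eigenfunctions, and the least eigenvalue $\kappa$ on $L^2_0$ is positive. Second, by Weyl's law,
\begin{equation}\label{eq:weyl}
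\dim E_\Lambda=O(\Lambda^{d/2})\qquad\text{for }\Lambda\ge1.
\end{equation}

For $f\in\Diff^1_{\vol}(M)$, the operator $U_f\phi=\phi\circ f^{-1}$ is unitary and preserves both $L^2_0$ and $H^1(M)$. Set $\Delta_f=U_f^{-1}\Delta U_f$. By the chain rule and a change of variables,
\begin{equation}\label{eq:form}
\Delta_f[\phi]=\Delta[U_f\phi]=\int|f_*\dd\phi|^2\,d\vol\qquad\text{for }\phi\in H^1(M).
\end{equation}

\subsection{Operator facts}
For $0<s<1$ and $h>0$ define
\[
V_h(t)=(1+ht)^{-s},\qquad t\ge0.
\]
The exponent $s$ will be fixed in Section \ref{sec:growth}. Note that $V_h(2t)=V_{2h}(t)$ and that $V_h(\Delta_f)[\phi]=V_h(\Delta)[U_f\phi]$.

The function $V_h$ reverses inequalities between operators. This is a form of the L\"owner--Heinz inequality \cite{Lowner, Heinz}, and we include the standard proof.

\begin{lem}[Monotonicity]\label{lem:mono}
Let $A$ and $B$ be nonnegative self-adjoint operators on Hilbert spaces $\mathcal H_1$ and $\mathcal H_2$. Let $S\colon\mathcal H_1\to\mathcal H_2$ be a linear map with $\|S\|\le1$ and $B[S\psi]\le A[\psi]$ for all $\psi\in\mathcal H_1$. Then
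\begin{equation}\label{eq:mono1}
V_h(A)[S^*u]\le V_h(B)[u]\qquad\text{for all }u\in\mathcal H_2.
\end{equation}
In particular, if $S^*S=1$, then
\begin{equation}\label{eq:mono2}
V_h(A)[\phi]\le V_h(B)[S\phi]\qquad\text{for all }\phi\in\mathcal H_1.
\end{equation}
\end{lem}

\begin{proof}
Let $a>0$. Completing the square gives
\begin{align*}
(a+hA)^{-1}[S^*u]&=\sup_\psi\big(2\re\langle u,S\psi\rangle-a\|\psi\|^2-hA[\psi]\big)\\
&\le\sup_\psi\big(2\re\langle u,S\psi\rangle-a\|S\psi\|^2-hB[S\psi]\big)\le(a+hB)^{-1}[u].
\end{align*}
Take $a=1+\tau$ and integrate, using
$V_h(t)=\frac{\sin\pi s}{\pi}\int_0^\infty(1+\tau+ht)^{-1}\tau^{-s}\,d\tau$.
This gives \eqref{eq:mono1}, and the choice $u=S\phi$ gives \eqref{eq:mono2}.
\end{proof}

\section{Outline of the paper}

\subsection{Description of the key step}
We show that, for suitable $s$ and small $h$, the squared norm $V_h(\Delta)[\phi]$ on $L^2_0$ shrinks in expectation by a definite factor in a fixed number of steps. In Example \ref{ex:linear} this is easy. There all the operators $\Delta_f$ are diagonal in the Fourier basis, with entries $|f_*\xi|^2$, so the claim is a scalar inequality for one covector at a time. That inequality is proved in Section \ref{sec:growth}.

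In general the operators $\Delta_f$ do not commute, and we proceed in three steps.
\begin{enumerate}
\item (High frequencies) Fourier transforms in small charts diagonalize all the forms \eqref{eq:form} at once, up to an absolute factor and a multiple of $\|\phi\|^2$. The latter error is harmless at high frequency.
\item (Low frequencies) On a fixed finite dimensional space, $V_h(\Delta_f)$ is $1-sh\Delta_f$ to first order in $h$. So it suffices that the Dirichlet energy grow on average, which is clear from \eqref{eq:form}. This step takes the place of ergodicity.
\item (Splitting) If a function is cut into low and high frequencies at a randomly chosen threshold, then the cross terms in \eqref{eq:form} are small on average.
\end{enumerate}
In steps (1) and (3) we only compare Dirichlet forms. Lemma \ref{lem:mono} transfers the comparisons to $V_h$ and places every lost factor \emph{inside} the argument of $V_h$, where the expansion absorbs it.

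Section \ref{sec:contraction} states the three steps as lemmas and combines them. The lemmas are proved in Sections \ref{sec:high} and \ref{sec:low}, and the mixing results are deduced in Section \ref{sec:mixing}.

\subsection{Origin of the tools}
The individual devices are classical. Negative moment bounds as in Section \ref{sec:growth} appear in \cite{BS} and \cite[\S4.4]{DD24}. Step (1) uses the IMS localization formula \cite[\S3.1]{CFKS}. The averaging in step (3) is the idea behind quasicentral approximate units \cite{Arveson}. The passage from second moments to almost sure mixing is of the kind used in \cite{DKK, DD25b}.

\section{Estimates on the growth of covectors}\label{sec:growth}

The hypothesis \eqref{eq:coexp} is used only through the following lemma.

\begin{lem}\label{lem:scalar}
There are $s\in(0,1)$ and $N\in\N$ such that the random map $f=f^N_\omega$ satisfies, for all $\xi\in T^*M$, $h>0$ and $c\ge0$,
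\begin{align}
\E\,|f_*\xi|^2&\ge32|\xi|^2,\label{eq:growth}\\
\E\,V_h(|f_*\xi|^2+c)&\le V_h(32|\xi|^2+c).\label{eq:scalar}
\end{align}
\end{lem}

\begin{proof}
For a unit covector $\xi$ let $Y=\ln|(f^{n_0}_\omega)_*\xi|^2$. Then $\E Y\ge2n_0\lambda$, and $|Y|\le L$ for a constant $L$ independent of $\xi$. Since $e^{-y}\le1-y+y^2$ for $|y|\le1$, we can fix a small $s\in(0,1)$ such that
\[
\E\,e^{-sY}\le\rho:=1-2sn_0\lambda+s^2L^2<1.
\]
By homogeneity and independence, $\E\,|(f^{kn_0}_\omega)_*\xi|^{-2s}\le\rho^k|\xi|^{-2s}$ for all $k\in\N$ and $\xi\ne0$. Taking $N=kn_0$ with $\rho^k\le32^{-s}$, we obtain
\begin{equation}\label{eq:moment}
\E\,|f_*\xi|^{-2s}\le(32|\xi|^2)^{-s}.
\end{equation}
As $t\mapsto t^{-s}$ is convex and decreasing, Jensen's inequality gives \eqref{eq:growth}. The function $g(y)=V_h(y^{-1/s}+c)$ is concave and increasing on $(0,\infty)$, because
\[
g'(y)=h\big((1+hc)y^{1/s}+h\big)^{-1-s}.
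\]
Hence $\E\,g(|f_*\xi|^{-2s})\le g\big((32|\xi|^2)^{-s}\big)$ by \eqref{eq:moment}, and this is \eqref{eq:scalar}. Both claims are trivial for $\xi=0$.
\end{proof}

We fix these $s$ and $N$. In Sections \ref{sec:contraction}--\ref{sec:low}, expectations are taken over $f=f^N_\omega$, and $\cF$ denotes the finite set of possible values of $f$.

\section{Contraction}\label{sec:contraction}

\subsection{Main contraction proposition}

\begin{prop}\label{prop:main}
For all sufficiently small $h>0$ and all $\phi\in L^2_0$,
\begin{equation}\label{eq:main}
\E\,V_h(\Delta)[U_f\phi]\le V_h(2\Delta)[\phi]\le\theta\,V_h(\Delta)[\phi],
\qquad\text{where }\theta=\Big(\frac{1+h\kappa}{1+2h\kappa}\Big)^{s}<1.
\end{equation}
\end{prop}

\subsection{Statements of the lemmas}

\begin{lem}[High Frequency Lemma]\label{lem:high}
There is $C_1\ge0$ such that, for all $h>0$ and $\phi\in L^2(M)$,
\[
\E\,V_h(\Delta_f+C_1)[\phi]\le V_h(4\Delta)[\phi].
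\]
\end{lem}

\begin{lem}[Low Frequency Lemma]\label{lem:low}
For each $\Lambda>0$ there is $h_0>0$ such that, for all $0<h\le h_0$ and $\phi\in E_\Lambda$,
\[
\E\,V_h(\Delta_f)[\phi]\le V_h(4\Delta)[\phi].
\]
\end{lem}

\begin{lem}[Splitting Lemma]\label{lem:split}
For each $C_1\ge0$ there are $J\in\N$ and $\Lambda_1<\cdots<\Lambda_J$ such that the projections $P_i=\Pi_{\Lambda_i}$ satisfy, for all $f\in\cF$ and $\phi\in L^2_0$,
\begin{equation}\label{eq:split}
\frac1J\sum_{i=1}^J\Big(\Delta_f[P_i\phi]+(\Delta_f+C_1)[P_i^\perp\phi]\Big)\le2\Delta_f[\phi].
\end{equation}
\end{lem}

\subsection{Proof of the main contraction proposition}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Take $C_1$ from Lemma \ref{lem:high}, then $P_1,\ldots,P_J$ from Lemma \ref{lem:split}, and then $h_0$ from Lemma \ref{lem:low} with $\Lambda=\Lambda_J$. The map
\[
S\colon L^2_0\to(L^2_0\oplus L^2_0)^J,\qquad S\phi=J^{-1/2}(P_i\phi,P_i^\perp\phi)_{i=1}^J,
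\]
satisfies $S^*S=1$. Let $B$ be the direct sum of $J$ copies of $\Delta_f\oplus(\Delta_f+C_1)$. Then \eqref{eq:split} reads $B[S\phi]\le2\Delta_f[\phi]$, so \eqref{eq:mono2} gives
\[
V_h(2\Delta_f)[\phi]\le\frac1J\sum_{i=1}^J\Big(V_h(\Delta_f)[P_i\phi]+V_h(\Delta_f+C_1)[P_i^\perp\phi]\Big).
\]
Let $h\le h_0$ and take expectations. By Lemmas \ref{lem:low} and \ref{lem:high},
\[
\E\,V_h(2\Delta_f)[\phi]\le\frac1J\sum_{i=1}^J\Big(V_h(4\Delta)[P_i\phi]+V_h(4\Delta)[P_i^\perp\phi]\Big)=V_h(4\Delta)[\phi],
\]
where the equality holds because $P_i$ commutes with $\Delta$. This is the first inequality in \eqref{eq:main}, with $2h$ in place of $h$. The second holds because $V_h(2t)\le\theta V_h(t)$ for $t\ge\kappa$.
\end{proof}

\section{Proof of the High Frequency Lemma}\label{sec:high}

\begin{proof}[Proof of Lemma \ref{lem:high}]
\textbf{Step 1.} (A local Fourier transform)
Every point of $M$ lies in a smooth chart in which $\vol$ is Lebesgue measure: if $\vol$ has density $p$ in a coordinate cube, replace the first coordinate by the integral of $p$ with respect to that coordinate. In such a chart, write $q_f(x,\xi)=|f_*\xi|^2$ for the covector at $x$ with components $\xi\in\R^d$. This is a positive definite quadratic form in $\xi$, continuous in $x$. So we can cover $M$ by finitely many such charts $O_j$, with points $x_j\in O_j$, such that
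\begin{equation}\label{eq:freeze}
\tfrac12q_f(x_j,\xi)\le q_f(x,\xi)\le2q_f(x_j,\xi)
\qquad\text{for }x\in O_j,\ \xi\in\R^d,\ f\in\cF\cup\{\id\}.
\end{equation}
Choose real functions $\chi_j\in C_c^\infty(O_j)$ with $\sum_j\chi_j^2=1$. Let $C_0$ be an upper bound for $2\sum_j|f_*\dd\chi_j|^2$ on $M$, valid for all $f\in\cF\cup\{\id\}$.

Let $X$ be the disjoint union of the spaces $T^*_{x_j}M$. Each is identified with $\R^d$ by its chart and carries Lebesgue measure. With $\hat v(\xi)=(2\pi)^{-d/2}\int e^{-i\xi\cdot x}v(x)\,dx$, define
\[
T\colon L^2(M)\to L^2(X),\qquad T\phi=\big(\widehat{\chi_j\phi}\big)_j.
\]
By Plancherel's theorem $T^*T=1$, and $T^*u=\sum_j\chi_jv_j$ if $u=(\hat v_j)_j$. Let $Q_f$ be the operator of multiplication by $|f_*\xi|^2$ on $L^2(X)$, and let $Q=Q_{\id}$. Again by Plancherel's theorem, $Q_f[u]$ is finite exactly when every $v_j$ lies in $H^1(\R^d)$, and then
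\begin{equation}\label{eq:planch}
Q_f[u]=\sum_j\int_{\R^d}q_f\big(x_j,\dd v_j(x)\big)\,dx.
\end{equation}

\noindent\textbf{Step 2.} (Comparison of Dirichlet forms)
We claim that, for $f\in\cF$, $\phi\in L^2(M)$ and $u\in L^2(X)$,
\begin{align}
Q_f[T\phi]&\le(2\Delta_f+C_0)[\phi],\label{eq:A}\\
\Delta[T^*u]&\le(4Q+C_0)[u].\label{eq:B}
\end{align}
We may assume that the right hand sides are finite. By \eqref{eq:planch} and \eqref{eq:freeze},
\[
Q_f[T\phi]\le2\sum_j\int|f_*\dd(\chi_j\phi)|^2\,d\vol
=2\Delta_f[\phi]+2\int|\phi|^2\sum_j|f_*\dd\chi_j|^2\,d\vol,
\]
where the cross terms cancel because $\sum_j\chi_j\dd\chi_j=0$. This proves \eqref{eq:A}.

Next, $\dd(T^*u)=\sum_j\chi_j\dd v_j+\sum_jv_j\dd\chi_j$. Applying the Cauchy--Schwarz inequality to each sum gives the pointwise bound
\[
|\dd(T^*u)|^2\le\sum_j\mathbf 1_{O_j}\big(2|\dd v_j|^2+C_0|v_j|^2\big).
\]
Integrating, and using \eqref{eq:freeze} and \eqref{eq:planch} with $f=\id$, we get \eqref{eq:B}.

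\smallskip
\noindent\textbf{Step 3.} (Conclusion)
For every $h>0$,
\[
\E\,V_h(2\Delta_f+9C_0)[\phi]\le\E\,V_h(Q_f+8C_0)[T\phi]\le V_h(32Q+8C_0)[T\phi]\le V_h(8\Delta)[\phi].
\]
The first inequality is \eqref{eq:mono2} with $S=T$; its hypothesis is \eqref{eq:A} with $8C_0\|\phi\|^2$ added to both sides. The second is \eqref{eq:scalar}, integrated over $X$ against $|T\phi|^2$. The third is \eqref{eq:mono1} with $S=T^*$, $A=32Q+8C_0$ and $B=8\Delta$; its hypothesis is \eqref{eq:B} multiplied by $8$. Replacing $h$ by $h/2$ proves the lemma with $C_1=9C_0/2$.
\end{proof}

\section{Proofs of the Low Frequency Lemma and the Splitting Lemma}\label{sec:low}

\begin{proof}[Proof of Lemma \ref{lem:low}]
Write $V_h=1-shW_h$, where $W_h(t)=\int_0^t(1+h\tau)^{-1-s}\,d\tau$. Each $W_h$ is bounded, and $W_h(t)$ increases to $t$ as $h$ decreases to $0$. By homogeneity it suffices to consider $\phi$ in the compact set $\mathcal S=\{\phi\in E_\Lambda:\Delta[\phi]=1\}$. For such $\phi$, monotone convergence, \eqref{eq:form} and \eqref{eq:growth} give
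\[
\lim_{h\to0}\E\,W_h(\Delta_f)[\phi]=\E\,\Delta_f[\phi]\ge32.
\]
So the open sets $\{\phi\in\mathcal S:\E\,W_h(\Delta_f)[\phi]>4\}$ cover $\mathcal S$. They grow as $h$ decreases, hence they equal $\mathcal S$ for all small $h$. For such $h$ and all $\phi\in\mathcal S$,
\[
\E\,W_h(\Delta_f)[\phi]>4\ge W_h(4\Delta)[\phi].
\]
Multiplying by $-sh$ and adding $\|\phi\|^2$ gives the claim.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:split}]
We may assume that $\phi$ lies in $\mathcal H=H^1(M)\cap L^2_0$, since otherwise the right hand side of \eqref{eq:split} is infinite. This is a Hilbert space with norm $\|\phi\|_1=\Delta[\phi]^{1/2}$. By \eqref{eq:form} there is $K\ge1$ such that
\[
K^{-1}\|\phi\|_1^2\le\Delta_f[\phi]\le K\|\phi\|_1^2\qquad\text{for }f\in\cF,\ \phi\in\mathcal H.
\]
Thus $\Delta_f[\phi]=\langle G_f\phi,\phi\rangle_1$ for a self-adjoint operator $G_f$ on $\mathcal H$ of norm at most $K$. Fix an integer $J\ge K(4+2K+C_1)$.

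On $\mathcal H$ the $\Pi_\Lambda$ are orthogonal projections of finite rank, and they converge strongly to the identity. So for fixed $\Lambda$, the operator $\Pi_{\Lambda'}^\perp G_f\Pi_\Lambda$ tends to zero in norm as $\Lambda'\to\infty$. We can therefore choose $J=\Lambda_0<\Lambda_1<\cdots<\Lambda_{J+1}$ successively so that $P_i=\Pi_{\Lambda_i}$ satisfy
\begin{equation}\label{eq:far}
\|P_{i+1}^\perp G_fP_i\|_{\mathcal H\to\mathcal H}\le1/J\qquad\text{for }0\le i\le J,\ f\in\cF.
\end{equation}

Normalize $\|\phi\|_1=1$ and put $\phi_i=(P_i-P_{i-1})\phi$, so that $\sum_{i=1}^{J+1}\|\phi_i\|_1^2\le1$. For $1\le i\le J$, the cross term $b_i=\langle G_fP_i\phi,P_i^\perp\phi\rangle_1$ decomposes as
\[
b_i=\langle G_fP_{i-1}\phi,P_i^\perp\phi\rangle_1+\langle G_f\phi_i,P_{i+1}^\perp\phi\rangle_1+\langle G_f\phi_i,\phi_{i+1}\rangle_1.
\]
By \eqref{eq:far}, $|b_i|\le2/J+K\|\phi_i\|_1\|\phi_{i+1}\|_1$, and hence $\sum_{i=1}^J|b_i|\le2+K$. Moreover,
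\[
\Delta_f[P_i\phi]+\Delta_f[P_i^\perp\phi]=\Delta_f[\phi]-2\re b_i
\qquad\text{and}\qquad
\|P_i^\perp\phi\|^2\le1/\Lambda_i\le1/J.
\]
So the left hand side of \eqref{eq:split} is at most
\[
\Delta_f[\phi]+\frac{4+2K+C_1}{J}\le\Delta_f[\phi]+K^{-1}\le2\Delta_f[\phi].\qedhere
\]
\end{proof}

\section{Mixing theorems}\label{sec:mixing}

In this section $D$ denotes constants that depend only on $M$, the tuple and $\beta$.

\subsection{Quenched exponential mixing}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:general}]
Fix $h\le1$ for which \eqref{eq:main} holds, and write $U^n_\omega=U_{f^n_\omega}$. Let $\phi\in L^2_0$. Conditioning on the first $n$ symbols and applying Proposition \ref{prop:main} to $U^n_\omega\phi$, we get
\[
\E\,V_h(\Delta)[U^{n+N}_\omega\phi]\le\theta\,\E\,V_h(\Delta)[U^n_\omega\phi].
\]
Also $V_h(\Delta)[U^n_\omega\phi]\le\|\phi\|^2$ for every $n$. So, with $\gamma=-N^{-1}\ln\theta>0$,
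\begin{equation}\label{eq:decay}
\E\,V_h(\Delta)[U^n_\omega\phi]\le\theta^{-1}e^{-\gamma n}\|\phi\|^2\qquad\text{for all }n\ge0.
\end{equation}

Given $n$, let $\Lambda=e^{\gamma n/(d+2)}$, and let $Z_n(\omega)$ be the operator norm of $\Pi_\Lambda U^n_\omega\Pi_\Lambda$ on $L^2_0$. Let $(e_k)$ be an orthonormal basis of $E_\Lambda$. Since $V_h\ge(2\Lambda)^{-1}$ on $[0,\Lambda]$, the bounds \eqref{eq:decay} and \eqref{eq:weyl} give
\begin{equation}\label{eq:Z}
\E\,Z_n^2\le\sum_k\E\,\|\Pi_\Lambda U^n_\omega e_k\|^2\le D\Lambda^{1+d/2}e^{-\gamma n}=De^{-\gamma n/2}.
\end{equation}

Now let $\phi,\psi\in C^\beta(M)$ have mean zero. Mollifying $\phi$ at scale $r=\Lambda^{-1/2}$ in a fixed finite atlas and subtracting the mean gives a smooth $\phi_r\in L^2_0$ with
$\|\phi-\phi_r\|\le Dr^\beta\|\phi\|_{C^\beta}$ and $\|\dd\phi_r\|\le Dr^{\beta-1}\|\phi\|_{C^\beta}$. Hence
\[
\|\Pi_\Lambda^\perp\phi\|\le\|\phi-\phi_r\|+\Lambda^{-1/2}\|\dd\phi_r\|\le De^{-\eta n}\|\phi\|_{C^\beta},
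\qquad\text{where }\eta=\frac{\beta\gamma}{2(d+2)}.
\]
The same bound holds for $\psi$. By volume preservation,
\begin{align*}
\left|\int\phi\cdot(\psi\circ f^n_\omega)\,d\vol\right|=|\langle U^n_\omega\phi,\bar\psi\rangle|
&\le Z_n\|\phi\|\|\psi\|+\|\Pi_\Lambda^\perp\phi\|\|\psi\|+\|\phi\|\|\Pi_\Lambda^\perp\psi\|\\
&\le\big(Z_n+De^{-\eta n}\big)\|\phi\|_{C^\beta}\|\psi\|_{C^\beta}.
\end{align*}
Subtracting the mean of a function at most doubles its H\"older norm. So \eqref{eq:mix} holds for all $\phi,\psi\in C^\beta(M)$ with
\[
C_\omega=4\Big(D+\sup_{n\ge0}e^{\eta n}Z_n(\omega)\Big).
\]
As $2\eta<\gamma/2$, the series $\sum_ne^{2\eta n}\,\E\,Z_n^2$ converges by \eqref{eq:Z}. Therefore $\E\,C_\omega^2<\infty$. In particular $C_\omega$ is almost surely finite, and Markov's inequality gives \eqref{eq:tail} with $D_1=\E\,C_\omega$.
\end{proof}

\begin{rem}
The same proof works if the maps are drawn independently from any compactly supported probability measure on $\Diff^1_{\vol}(M)$ that satisfies \eqref{eq:coexp}. Finiteness was used only to obtain the constants $L$, $C_0$, $K$ and to arrange \eqref{eq:freeze} and \eqref{eq:far}. All of this can be done uniformly over a compact family, because $q_f$ and $G_f$ depend continuously on $f$ in the $C^1$ topology.
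\end{rem}

\subsection{Annealed exponential mixing}
The last deduction follows \cite{DD24}.

\begin{proof}[Proof of Corollary \ref{cor:annealed}]
Normalize $\|\Phi\|_{C^\beta}=\|\Psi\|_{C^\beta}=1$, and let $\Phi_0(\omega)$ and $\Psi_0(\omega)$ be the averages of $\Phi(\omega,\cdot)$ and $\Psi(\omega,\cdot)$ over $M$. Apply \eqref{eq:mix} to $\Phi(\omega,\cdot)$ and $\Psi(\sigma^n\omega,\cdot)$ and integrate in $\omega$. This gives
\[
\left|\int\Phi\cdot(\Psi\circ F^n)\,d\nu-\E\big[\Phi_0\cdot(\Psi_0\circ\sigma^n)\big]\right|\le e^{-\eta n}\,\E\,C_\omega.
\]
The conditional expectation of $\Phi_0$ given $\omega_1,\ldots,\omega_n$ is within $2^{-\beta n}$ of $\Phi_0$, has the same mean, and is independent of $\Psi_0\circ\sigma^n$. So $\E[\Phi_0\cdot(\Psi_0\circ\sigma^n)]$ differs from $\int\Phi\,d\nu\int\Psi\,d\nu$ by at most $2^{-\beta n}$, which proves the estimate. Since H\"older functions are dense in $L^2(\nu)$, the map $F$ is mixing, and so its powers are ergodic.
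\end{proof}

\end{document}
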